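\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
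\newcommand{\la}{\mathrm{la}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}

\begin{document}
\title[Classicality on eigenvarieties]{Fontaine Operator and Classicality on Eigenvarieties of Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Kisin's classicality theorem to reductive groups of any type. Under standard hypotheses on completed cohomology and Galois representations, an eigensystem of finite slope is classical if it is de Rham at $p$ with regular weights and regular Frobenius. This applies to definite symplectic and odd orthogonal groups, and to Siegel modular varieties of any genus. For Shimura varieties we also treat the irregular weights of non-degenerate limits of discrete series. There is no bound on the slope, and no patching. The proof assembles all theta operators into one vector, which is the diagonal part of a Fontaine operator.
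\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $p$ be a prime, $F$ a totally real field, and $\bG$ a connected reductive group over $F$, split at the places above $p$. Fix a tame level $K^p$, and let $\Pi$ be the completed cohomology of $\bG$, localized at a maximal ideal $\fm$ of the Hecke algebra. We suppose either that $\bG$ is compact at infinity, or that it defines Shimura varieties $X_K$ of dimension $d$ such that, for all $K_p$,
\begin{equation}\tag{V}
H^i_c(X_{K^pK_p},\mathbb{F}_p)_\fm\xrightarrow{\sim}H^i(X_{K^pK_p},\mathbb{F}_p)_\fm\ \text{ for all $i$, and both vanish for } i\ne d .
\end{equation}
The isomorphism is a non-Eisenstein condition. For the vanishing at generic $\fm$, see \cite{CS17,HL23,YZ25}.

The Jacquet module of $\Pi$ defines the eigenvariety $\mE$ of \cite{Eme06b}. Its points are pairs $x=(\fp,\delta)$, where $\fp$ is a system of Hecke eigenvalues and $\delta$ is a character of the torus at $p$. The Fontaine--Mazur conjecture predicts that $\fp$ is classical once its Galois representation $\rho_x$ is de Rham. We prove this in all types.

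\begin{thm}[Theorems \ref{thmRegular} and \ref{thmIrregular}]\label{thmIntro}
Let $x=(\fp,\delta)\in\mE$ with $\delta$ locally algebraic. Assume that Galois representations exist near $\fp$ and satisfy local--global compatibility at $p$, in the sense of {\rm(H2)} in Subsection \ref{subsecHyp}. Assume that $\rho_x$ is de Rham and $\varphi$-regular (Definition \ref{dfnPhiReg}) at the places above $p$.
\begin{enumerate}
\item If the Hodge--Tate weights of $\rho_x$ are regular, then $\fp$ is classical.
\item Suppose that $\bG$ defines a Shimura variety as in Subsection \ref{subsecIrr}, whose cohomology carries the expected Galois representation {\rm(H3)}. If the weight of $x$ is that of a non-degenerate limit of discrete series, then $\fp$ occurs in the coherent cohomology of an automorphic vector bundle.
\end{enumerate}
\end{thm}

For a representation into $\GL_n$ arising in this way, $\varphi$-regular means that the $n$ characters of its semisimplified Weil--Deligne representation are distinct. Ramification and monodromy are allowed. The hypotheses can be verified in the following cases.

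\begin{thm}[Corollaries \ref{corClassical} and \ref{corGSp4}]\label{thmIntroEx}
Let $x=(\fp,\delta)\in\mE$ with $\delta$ locally algebraic.
\begin{enumerate}
\item Let $\bG$ be a form of $\mathrm{Sp}_{2g}$ or $\mathrm{SO}_{2g+1}$ which is compact at infinity and split at all finite places, or let $\bG=\GSp_{2g}/\QQ$ and assume {\rm(V)}. If the standard Galois representation $\rho_x$ is absolutely irreducible, and is de Rham and $\varphi$-regular with distinct Hodge--Tate weights above $p$, then it comes from a classical eigenform of tame level $K^p$.
\item Let $\bG=\GSp_4/\QQ$ with $p$ odd. Assume {\rm(V)}, and that the four-dimensional representation $\bar\rho_\fm$ is absolutely irreducible. If $\rho_x$ is de Rham and $\varphi$-regular at $p$, and its Hodge--Tate weights are not all equal, then $\fp$ occurs in classical coherent cohomology.
\end{enumerate}
\end{thm}

\begin{rmk}[Earlier work]
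For $\GL_2/\QQ$ and weight at least two, the result is due to Kisin \cite{Kis03}. Pan \cite{Pan22,Pan22b} and Jiang \cite{Jia23} removed the finite slope assumption, Pan also treated weight one, and Jiang \cite{Jia26a,Jia26b} treated Hilbert modular forms of regular weight. In higher rank, Breuil, Hellmann and Schraen \cite{BHS19} proved part (1) of Theorem \ref{thmIntro} for generic crystalline points on definite unitary groups, by patching and under the Taylor--Wiles hypotheses. In irregular weight, Boxer, Calegari, Gee and Pilloni \cite{BCGP25} proved a classicality theorem for \emph{ordinary} Siegel forms of genus two and weight two. Theorem \ref{thmIntroEx}(2) includes these weights, which are those of abelian surfaces, at every finite slope.
\end{rmk}

\begin{rmk}
We do not treat infinite slope. Also, the conclusion concerns the eigensystem and not each eigenform. This is unavoidable in higher rank, by \cite{HHS24}.
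\end{rmk}

Here is how the proof goes in regular weight. Write $\delta$ as an algebraic character times a smooth character $\chi$, and let $\lambda$ be the dominant weight linked to $\delta$. For each $w$ in the Weyl group, the forms of weight $w\cdot\lambda$ with generalized eigenvalues $(\fp,\chi)$ form a finite-dimensional space. These spaces are connected by the theta operators of the BGG complex. Using the big projective object of category $\mO$, we glue them into a single space $M\neq0$. The center of the enveloping algebra acts on $M$ through a vector $a=(a_1,\dots,a_r)$ of commuting nilpotent operators, and $\sum a_i^2=0$ in orthonormal coordinates. For $\GL_2$, the vector $a$ is the theta operator. Clifford multiplication by $a$ has square zero, so it has a homology group $H(a,M)$. We prove two statements.

\begin{thm}[Proposition \ref{propCriterion} and Subsection \ref{subsecReg}]
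If $\fp$ is not classical, then $H(a,M)=0$.
\end{thm}

\begin{thm}[Proposition \ref{propTwoForms}]
Let $\Theta$ be the Fontaine operator of the deformation of $\rho_x$ carried by $M$. In a basis adapted to the Hodge filtration, $\Theta$ is triangular with diagonal part $a$. In a basis adapted to the triangulation, $\Theta$ is strictly triangular.
\end{thm}

Clifford homology does not depend on the basis. If $\fp$ is not classical, the first basis gives $H(\Theta,M)=0$. In the second basis, $H(\Theta,M)$ is the Koszul homology of the entries of $\Theta$. These entries are nilpotent because $\rho_x$ is de Rham, so the Koszul homology is nonzero. This is the desired contradiction. In irregular weight, the role of $a$ is played by the horizontal action of geometric Sen theory.

\begin{rmk}[Sources of the ideas]
The use of the Fontaine operator for classicality, and its comparison with theta operators, come from \cite{Pan22b,Jia23}. The functor on category $\mO$, and the two flags preserved by $\Theta$, come from \cite{BHS19}; its deformed version appears in \cite{HHS24}. The structure of the big projective is due to Soergel \cite{Soe90}. The homotopy in Proposition \ref{propBigProj} is a form of the vanishing of wide edges for a quadratic potential in \cite{KR08}. Lemma \ref{lemTwist} is the translation argument of Beilinson--Bernstein, as used in \cite{LP26}.
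\end{rmk}

\subsection{Organization}
Section \ref{secPrereq} fixes the setting and collects what we need on eigenvarieties and Galois representations. Section \ref{secTheta} is purely algebraic, and introduces Clifford homology. Section \ref{secProof} proves Theorem \ref{thmIntro}, and Section \ref{secArith} deduces Theorem \ref{thmIntroEx}.

\subsection{Notations and conventions}
Put $F_p:=F\otimes\QQ_p=\prod_{v\mid p}F_v$. The coefficient field $E\subset\Cp$ is a sufficiently large finite extension of $\QQ_p$. Let $G:=\bG(F_p)$, with Borel subgroup $B=TN$. Let $\fg,\fb,\ft$ be the Lie algebras over $\QQ_p$, tensored with $E$, and let $W$ be the Weyl group of $\fg$. Fix $\rho_0\in\ft^*$ taking the value $1$ on all simple coroots. We identify $\operatorname{Spec}Z(\fg)$ with $\ft^*/W$, so that the Verma module $\Delta(\lambda)$ and its simple quotient $L(\lambda)$ have infinitesimal character $\lambda+\rho_0$.

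Characters of $T$ are identified with homomorphisms from $F_p^\times$ to the dual torus $\hat T\subset\hat\bG$. The cyclotomic character has Sen operator $1$. The rank one $(\varphi,\Gamma)$-module $\mR(\varepsilon)$ attached to a character $\varepsilon$ has Sen operator $d\varepsilon$. A subscript $\Cp$ denotes completed base change from $E$ to $\Cp$.

\section{Prerequisites}\label{secPrereq}
Subsection \ref{subsecSetup} recalls the eigenvariety. Subsections \ref{subsecFontaine} and \ref{subsecFlags} discuss the Fontaine operator and triangulations for a reductive target group. Subsection \ref{subsecHyp} states the Galois-theoretic hypothesis.

\subsection{Setup}\label{subsecSetup}
Until Subsection \ref{subsecIrr}, we only use the following property of $\Pi$.
\begin{itemize}
\item[(H1)] $\Pi$ is an admissible unitary Banach representation of $G$ over $E$. For some compact open subgroup $K$, the restriction $\Pi|_K$ is a direct summand of $C^0(K,E)^m$. A complete Noetherian local $\mO_E$-algebra $\TT$ with finite residue field acts continuously on $\Pi$, commuting with $G$.
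\end{itemize}
The condition on $\Pi|_K$ is automatic for definite groups, and follows from (V) for Shimura varieties. By the Poincar\'e lemma for locally analytic functions (cf.\ \cite[\S3]{ST05}), it gives
\begin{equation}\label{eqAcyclic}
\Ext^i_\fg(\Delta(\lambda),\Pi^\la)=0,\qquad \Ext^i_\fg(L,\Pi^\la)=0\qquad(i>0)
\end{equation}
for every weight $\lambda$ and every finite-dimensional $\fg$-module $L$.

Let $T_0\subset T$ be the maximal compact subgroup, and $N_0\subset N$ a compact open subgroup normalized by $T_0$. The monoid $T^+$ of elements contracting $N_0$ acts on $\Pi^{\la,N_0}$ by Hecke operators. The Jacquet module $J_B(\Pi^\la)$ is dual to a coherent sheaf $\mM$ on the product of $(\operatorname{Spf}\TT)^\rig$ with the character variety of $T$. The \emph{eigenvariety} $\mE$ is the scheme-theoretic support of $\mM$. \emph{Weight space} is the character variety of $T_0$. We use two facts from \cite[Proposition 4.2.36 and its proof]{Eme06a}; see also \cite[\S\S3.3, 5.2]{BHS17}.
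\begin{itemize}
\item[(J1)] Fix an infinitesimal neighborhood of a point of weight space, a strictly contracting $z\in T^+$, and $c\in E^\times$. The corresponding subspace of $\Pi^{\la,N_0}$ is the direct sum of a finite-dimensional space on which $z-c$ is nilpotent, and a space on which $z-c$ is bijective.
\item[(J2)] Locally on $\mE$, the sheaf $\mM$ is finite projective over weight space.
\end{itemize}

\subsection{The Fontaine operator}\label{subsecFontaine}
Let $H$ be a split connected reductive group, with Borel subgroup $B_H=T_HN_H$. Let $\fh,\ft_H,\fn_H$ be the Lie algebras of the groups of $F_p$-points, tensored with $E$. Each is a sum indexed by the embeddings $\sigma:F\to E$. Let $W_H$ be the Weyl group of $\fh$. A \emph{local Galois representation} $\rho$ over an $E$-algebra $A$ is a collection of continuous homomorphisms $\rho_v:\mathrm{Gal}_{F_v}\to H(A)$ for $v\mid p$.

Let $A$ be local Artinian with residue field $E$, and assume that the reduction of $\rho$ is de Rham. For a representation $U$ of $H$, consider Fontaine's module $D_{\mathrm{dif}}(U\circ\rho_v)$ over $F_v(\zeta_{p^\infty})((t))\otimes A$, with the operator $\nabla$ coming from $\operatorname{Lie}\Gamma$ \cite{Fon04}. Let $\mathbf D(U)$ be the generalized kernel of $\nabla$, with its $t$-adic filtration. Its $i$-th graded piece is the generalized $(-i)$-eigenspace of the Sen operator, and so is flat over $A$. Thus $\mathbf D$ is an exact filtered tensor functor, and $\nabla$ is a tensor derivation of it.

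For each $\sigma$, choose an extension $F_v(\zeta_{p^\infty})\to\Cp$, and base change $\mathbf D$ to $A_{\Cp}$. This ring is strictly Henselian, so the filtration can be split \cite[IV.2]{Saa72} and the functor can be trivialized. Then $\nabla$ becomes an element
\[\Theta\in\fh\otimes A_{\Cp},\]
well defined up to conjugation. It is the \emph{Fontaine operator}. It vanishes modulo the maximal ideal, since the reduction of $\rho$ is de Rham.

Let $\nu_H\in\ft_H$ be conjugate to the Sen operator of the reduction. Let $\fl$ be its centralizer in $\fh$, and $\fu$ the sum of its negative eigenspaces in $\fh$. The operator $\nabla$ preserves the filtration. In a trivialization adapted to a splitting, we therefore have
\begin{equation}\label{eqHodge}
\Theta=\Theta_\fl+\Theta_\fu\in(\fl\oplus\fu)\otimes A_{\Cp},\qquad\text{and the Sen operator of $\rho$ is }\nu_H+\Theta_\fl .
\end{equation}
Filtered trivializations form a torsor under a smooth parabolic subgroup. They can thus be chosen compatibly over all Artinian quotients of a complete local ring.

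\subsection{Flags}\label{subsecFlags}
Fix generators $\omega_i$ of the monoid of dominant weights of $H$, and let $U_i$ be the corresponding irreducible representations. The flag variety $H/B_H$ is the subscheme of $\prod_i\mathbb P(U_i)$ defined by the \emph{Pl\"ucker relations}: every tensor product of the given lines lies in the Cartan component.

\begin{dfn}
Let $\rho$ be a local Galois representation over an affinoid algebra $A$, and $\varepsilon:F_p^\times\to T_H(A)$ a continuous homomorphism. A \emph{flag of parameter $\varepsilon$ and order $k$} consists, for each $v$ and $i$, of a map of $(\varphi,\Gamma)$-modules
\[s_i:\mR_A(\omega_i\circ\varepsilon_v)\to t^{-k}D_\rig(U_i\circ\rho_v).\]
The $s_i$ are required to be nonzero at every point, and to satisfy the Pl\"ucker relations.
\end{dfn}
Multiplying $\varepsilon$ by a fixed algebraic homomorphism turns flags into flags, at the cost of increasing $k$ by a fixed amount.

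\begin{dfn}\label{dfnPhiReg}
A de Rham local Galois representation over $E$ is \emph{$\varphi$-regular} if, for each $v$, the centralizer in $H$ of its semisimplified Weil--Deligne representation is a maximal torus.
\end{dfn}

The next proposition is a version for $H$ of results in \cite[\S\S3.4, 3.7]{BHS19}.

\begin{prop}\label{propFlags}
Fix $(A,\rho,\varepsilon,k)$. Let $x$ be an $E$-point of $\operatorname{Sp}A$ at which $\rho$ is de Rham and $\varphi$-regular, and $\varepsilon$ is smooth. Over a Zariski neighborhood of $x$, flags up to scaling are represented by a closed subspace, compatibly with base change. If $A$ is reduced and flags exist at a Zariski dense set of points, this subspace is the whole neighborhood.
\end{prop}
\begin{proof}
By \cite[Theorems 4.4.3 and 4.4.5]{KPX14}, the cohomology of a family of $(\varphi,\Gamma)$-modules is computed, after any base change, by a complex of finite projective $A$-modules in degrees $[0,2]$. So flags up to scaling are represented by a closed subspace $\mathcal Y$ of a product of projective bundles over $\operatorname{Sp}A$. It suffices to show that the fiber $\mathcal Y_x$ is empty or a reduced point. Indeed, the proper map $\mathcal Y\to\operatorname{Sp}A$ is then a closed immersion near $x$, and both assertions follow.

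Fix $v$. For a de Rham module $D$, Berger's theory \cite{Ber08} identifies $D[1/t]^{\varphi=1,\Gamma=1}$ with $D_{\mathrm{cris}}(D)^{\varphi=1}$, and hence with the invariants of the Weil--Deligne representation of $D$. This is compatible with tensor products. So, after extending scalars, $\mathcal Y_x$ embeds in the subscheme of $H/B_H$ where the Weil group acts on the $i$-th line by $\omega_i\circ\varepsilon_x$.

Suppose this subscheme is nonempty. After conjugation, the Zariski closure of the image of the Weil group lies in $B_H$, and contains the closure $S_0\subset T_H$ of the image of $\varepsilon_x$. By $\varphi$-regularity, the centralizer of $S_0$ is $T_H$. Hence $(H/B_H)^{S_0}$ is the reduced set of $T_H$-fixed points, and $S_0$ acts on the lines by the prescribed characters at only one of them.
\end{proof}

\begin{lem}\label{lemStrict}
Let $A$ and $\rho$ be as in Subsection \ref{subsecFontaine}. If $\rho$ has a flag of smooth parameter, then $\Theta$ is conjugate to an element of $\fn_H\otimes\fm_{A_{\Cp}}$.
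\end{lem}
\begin{proof}
The Fontaine operator of $\mR_A(\omega_i\circ\varepsilon_v)$ is zero, so $s_i$ gives a vector of $U_i\otimes A_{\Cp}$ killed by $\Theta$. This vector is nonzero modulo the maximal ideal for every $\sigma$, because $D_{\mathrm{cris}}^{\varphi=1}\otimes_{\QQ_p}F_v(\zeta_{p^\infty})$ injects into $D_{\mathrm{dif}}$. By the Pl\"ucker relations, we can conjugate so that these vectors span the highest weight lines. The common annihilator of these lines is $\fn_H$. Finally, $\Theta$ vanishes modulo the maximal ideal.
\end{proof}

\subsection{Local--global compatibility}\label{subsecHyp}
Over a finite extension of $E$, call a pair $(\rho,\varepsilon)$ \emph{refined} if $\rho$ has a flag of parameter $\varepsilon$ and order $0$, and its Sen operator has the same image as $d\varepsilon$ in $\ft_H/W_H$. For example, a trianguline representation with its parameter is refined. Fix an $E$-point $\fp$ of $(\operatorname{Spf}\TT)^\rig$.
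\begin{itemize}
\item[(H2)] We are given a homomorphism $r:\hat\bG\to H$ with central kernel and $r(\hat T)\subset T_H$, a locally algebraic $\eta:F_p^\times\to T_H(E)$ with $d\eta-r(\rho_0)$ central, and a local Galois representation $\rho$ over an affinoid neighborhood of $\fp$. Every point of $\mE$ above $\fp$ with locally algebraic character has a reduced affinoid neighborhood, in which the points $z$ with $(\rho_z,\eta\cdot r(\delta_z))$ refined are Zariski dense.
\end{itemize}
Section \ref{secArith} deduces this from local--global compatibility for classical forms.

\section{Theta operators and Clifford homology}\label{secTheta}
In this section, the ground field is any field of characteristic zero over which $\fg$ is split. The main result is Proposition \ref{propCriterion}.

\subsection{Clifford homology}
Let $(Q,q)$ be a nondegenerate quadratic space, $A$ a commutative algebra, and $M$ an $A$-module. Let $v\in Q\otimes A$ satisfy $q(v)=0$. Left multiplication by $v$ on $\Cl(Q)\otimes M$ has square zero. We write $H(v,M)$ for its kernel modulo its image.

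\begin{lem}\label{lemClifford}
\begin{enumerate}
\item $H(v,M)\cong H(gv,M)$ for every $g\in\mathrm O(Q)(A)$.
\item Let $S$ be a nonzero $\mathbb Z/2$-graded $\Cl(Q)$-module. Then $H(v,M)=0$ if and only if $v$ is exact on $S\otimes M$. In particular, vanishing is unaffected by enlarging $Q$.
\item Let $Q=Q_1\perp Q_2$, and let $I\subset Q_2$ be totally isotropic. Suppose $v=v_1+v_2$ with $v_1\in Q_1\otimes A$ and $v_2\in I\otimes A$. If $H(v_1,M)=0$, then $H(v,M)=0$.
\item Let $A$ be local Artinian, $M\ne0$, and $v\in I\otimes\fm_A$ with $I\subset Q$ totally isotropic. Then $H(v,M)\ne0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The isometry $g$ extends to an automorphism of $\Cl(Q)\otimes A$.

(2) The algebra $\Cl(Q)$ is graded simple. So every graded module is a sum of copies of one graded simple module and of its parity shift.

(3) The subspaces $\Cl(Q_1)\otimes I^j\Cl(Q_2)\otimes M$ form a finite filtration. On its graded pieces, $v$ acts as $v_1$.

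(4) The algebra $\Cl(Q)$ is free over $\bigwedge I$. So $H(v,M)$ is a sum of copies of the Koszul cohomology of the coordinates of $v$ on $M$. The top Koszul cohomology group surjects onto $M/\fm_AM\ne0$.
\end{proof}

\subsection{The big projective}
Let $\lambda$ be a dominant algebraic weight, $\nu:=\lambda+\rho_0$, and $\mO_\lambda$ the corresponding regular block of category $\mO$. Let $P$ be the component in $\mO_\lambda$ of $\Delta(-\rho_0)\otimes L(\nu)$. It is both the projective cover and the injective hull of the antidominant simple module \cite[4.10, 7.16]{Hum08}.

Since $\nu$ is regular, the completion of $Z(\fg)$ at $\nu$ is the ring of formal functions of a variable $\nu+a\in\ft^*$. We regard $a$ as the tautological element of $\ft^*$ with coefficients in this ring. We need two results from \cite[Endomorphismensatz and Theorem 10]{Soe90}. First, the ring acts on $\mO_\lambda$ through the coinvariant algebra $\mathcal C$, its quotient by the $W$-invariant polynomials in $a$ without constant term. Second, the functor $\mathbb V:=\Hom(P,-)$ and the wall-crossing functor $\theta_s$ of a simple reflection $s$ satisfy
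\begin{equation}\label{eqSoergel}
\mathbb V\theta_s\cong\mathcal C\otimes_{\mathcal C^s}\mathbb V .
\end{equation}

Let $\fa\subset\ft^*$ be the span of the roots, with any nondegenerate $W$-invariant quadratic form $q$. Then $a\in\fa\otimes\mathcal C$ and $q(a)=0$. Thus $H(a,P)$ is defined, and is an object of $\mO_\lambda$.

\begin{prop}\label{propBigProj}
Every composition factor of $H(a,P)$ is isomorphic to $L(\lambda)$.
\end{prop}
\begin{proof}
The projective cover of any other simple object is a summand of $\theta_sP'$, for some $s$ and some projective $P'$. So it suffices to show that $H(a,M)=0$ for $M:=\Hom(\theta_sP',P)$.

Let $\alpha$ be the root of $s$. Write $a=\alpha\otimes x+a'$ with $a'\in\alpha^\perp\otimes\mathcal C^s$. Then $\mathcal C=\mathcal C^s\oplus x\,\mathcal C^s$ and $x^2\in\mathcal C^s$. The $\mathcal C^s$-linear operator $\partial(f+xg):=g$ satisfies $x\partial+\partial x=1$. By \eqref{eqSoergel}, the module $\mathbb V\theta_sP'$ carries such an operator. So does $M$, because $\Hom(-,P)\cong\mathbb V(-)^*$. On $\Cl(\fa)\otimes M$, the element $\alpha$ anticommutes with $a'$, and hence
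\[a\,(\alpha\otimes\partial)+(\alpha\otimes\partial)\,a=q(\alpha)(x\partial+\partial x)=q(\alpha)\ne0 .\]
So the complex is contractible.
\end{proof}

\subsection{A vanishing criterion}
The operator $\tau$ below is only needed in irregular weight. For $\tau=0$, ``$\tau$ is bijective'' means ``is zero''.

\begin{prop}\label{propCriterion}
Let $(\Phi^i)_{i\in\mathbb Z}$ be a linear contravariant cohomological functor on $\mO_\lambda$, with an endomorphism $\tau$, and with $\Phi^i=0$ for $|i|\gg0$. Assume that $\Phi^i(L(\lambda))=0$ for all $i$, and that $\tau$ is bijective on $\Phi^i(P)$ for all $i$ other than some $d$. Then $\tau$ is bijective on $H(a,\Phi^d(P))$.
\end{prop}
\begin{proof}
Let $Z$ and $Z'$ be the kernel and image of $a$ on $\Cl(\fa)\otimes P$. By Proposition \ref{propBigProj}, $\Phi^i(Z)\cong\Phi^i(Z')$. Call this group $A^i$, and put $C^i:=\Phi^i(\Cl(\fa)\otimes P)$. We get a long exact sequence
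\[\cdots\to A^i\xrightarrow{f^i}C^i\xrightarrow{g^i}A^i\to A^{i+1}\xrightarrow{f^{i+1}}\cdots,\]
in which $f^ig^i$ is induced by $a$. The Clifford algebra is self-dual, so the homology of $f^dg^d$ is $H(a,\Phi^d(P))$. Call a module \emph{good} if $\tau$ is bijective on it. Good modules are closed under kernels, cokernels and extensions.

Let $i>d$, and suppose that $A^{i+1}$ is good. Then $\Coker g^i=\Ker f^{i+1}$ is good, so $\tau$ is surjective on $A^i$. Hence $\im f^i\subset C^i$ is good. So $\im g^i$ is good, and so is $A^i$.

Let $i<d$, and suppose that $A^{i-1}$ is good. Then $\Ker f^i=\Coker g^{i-1}$ is good, so $\tau$ is injective on $A^i$. Hence $\im g^i$ is good. So $\im f^i$ is good, and so is $A^i$.

By induction from both ends, $A^i$ is good for all $i\ne d$. Therefore $\Ker f^d$ and $\Coker g^d$ are good. The homology of $f^dg^d$ is an extension of the kernel of $\Ker f^d\to\Coker g^d$ by its cokernel, so it is good.
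\end{proof}

\section{Proof of the main theorem}\label{secProof}
Throughout this section, assume (H1) and (H2). Fix an $E$-point $x=(\fp,\delta)$ of $\mE$ such that $\rho_x$ is de Rham and $\varphi$-regular. Write $\delta=\lambda_x\chi$, with $\lambda_x$ algebraic and $\chi$ smooth. Let $\nu$ be the dominant element of $W(\lambda_x+\rho_0)$, and $W_\nu$ its stabilizer. We do not yet assume that $\nu$ is regular.

\subsection{Strategy of the proof}
Consider $\GL_2(\QQ_p)$ in regular weight, and put $\lambda=\nu-\rho_0$. The module $P$ is an extension of $\Delta(s\cdot\lambda)$ by $\Delta(\lambda)$. Up to a scalar, $a$ is the composite $P\to\Delta(s\cdot\lambda)\to\Delta(\lambda)\to P$. So it acts on the associated space of forms $M$ through the theta operator. If there are no classical forms, then $\Ker a=aM$. The two triangular forms of the Fontaine operator give
\[\begin{pmatrix}a&*\\0&-a\end{pmatrix}=c\begin{pmatrix}-uv&u^2\\-v^2&uv\end{pmatrix},\]
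where $c$ is nilpotent because $\rho_x$ is de Rham. Then $av=0$, so $vM\subset aM\subset cvM$. Hence $vM=0$, then $aM=0$, and finally $M=0$. Lemma \ref{lemClifford} replaces this computation in general. What remains is to construct $M$, and to check that the triangulations at the different weights glue.

\subsection{Gluing the companion weights}\label{subsecGlue}
Let $X$ be a $\fg$-module with a finite filtration by Verma modules of algebraic highest weight. We do not require $\ft$ to act semisimply. Let $N$ act on $X$ by exponentiation, and let $T$ act on each generalized weight space by the corresponding algebraic character. Then $B$ acts on $\Hom_\fg(X,\Pi^\la)$ by conjugation. The action of $N$ is smooth, and that of $T_0$ is locally finite. Define
\[J(X)\subset\Hom_\fg(X,\Pi^\la)^{N_0}\]
to be the generalized eigenspace on which $\TT$ acts through $\fp$ and $T^+$ acts through $\chi$.

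By \eqref{eqAcyclic}, the functor $\Hom_\fg(-,\Pi^\la)$ is exact on such modules. The decomposition in (J1) passes to extensions. So $J(X)$ is finite-dimensional, and is a functorial direct summand of $\Hom_\fg(X,\Pi^\la)$. In particular, $J$ is exact. The projector onto $J(X)$ commutes with every operator that commutes with $B$ and $\TT$. The same holds after base change to $\Cp$.

Let $S$ be the ring of formal functions of a variable $y\in\ft^*$, with maximal ideal $\fm_S$. Put $\Delta_k(\lambda):=U(\fg)\otimes_{U(\fb)}S/\fm_S^k$, where $\ft$ acts by $\lambda+y$. Let $P_k$ be the summand of $\Delta_k(-\rho_0)\otimes L(\nu)$ with generalized infinitesimal character $\nu$. If $\nu$ is regular, then $P_1=P$. Extremal weights have multiplicity one, so $P_k$ is filtered by the modules $\Delta_k(w\nu-\rho_0)$ for $w\in W/W_\nu$, each occurring once. Put
\[\bM:=\varprojlim_kJ(P_k)^*,\qquad x_w:=(\fp,(w\nu-\rho_0)\chi).\]
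Let $\hat\mM_w$ and $\hat\mO_w$ be the completed stalks of $\mM$ and $\mO_\mE$ at $x_w$, understood to be zero if $x_w\notin\mE$. Then $\bM$ is filtered by the $\hat\mM_w$. By (J2), it is finite free over $S$. Since $x$ is one of the $x_w$, we have $J(P_1)\ne0$.

Let $R\subset\End_S(\bM)$ be the $S$-algebra generated by $\TT$, $T$ and $Z(\fg)$. It is a finite local $S$-algebra with residue field $E$. Pulling back $\rho$ gives compatible local Galois representations over its Artinian quotients.

\begin{lem}\label{lemInject}
The map $R\to\prod_w\hat\mO_w$ is injective. The same holds after base change to $\Cp$, and $R_{\Cp}$ is reduced.
\end{lem}
\begin{proof}
The center $Z(\fg)$ acts on $\hat\mM_w$ through the point $\nu+w^{-1}y$ of $\ft^*/W$. Over $\operatorname{Frac}S$, these points are distinct for distinct $w\in W/W_\nu$. So the filtration of $\bM\otimes_S\operatorname{Frac}S$ splits $R$-linearly. This proves the first assertion. The others follow because $S\to S_{\Cp}$ is flat, and each $\hat\mO_w\otimes_S\operatorname{Frac}S$ is an \'etale algebra by (H2).
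\end{proof}

Put $A:=(R/\fm_SR)_{\Cp}$ and $M:=J(P_1)_{\Cp}$. Then $A$ is local Artinian, and $M$ is a nonzero $A$-module. Put $\nu_H:=r(\nu)+d\eta-r(\rho_0)$. Let $\fl$ be its centralizer, with Weyl group $W_\fl$.

\begin{prop}\label{propTwoForms}
\begin{enumerate}
\item Over $A$, the Fontaine operator is conjugate to an element of $\fn_H\otimes\fm_A$.
\item Over $R_{\Cp}$, it has the form \eqref{eqHodge}. On $\hat\mO_{w,\Cp}$, the elements $\Theta_\fl$ and $r(w^{-1}y)$ have the same image in $\ft_H/W_\fl$.
\item If $\nu_H$ is regular, then $\nu$ is regular and $\Theta_\fl=r(a)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $\chi_R:T\to R^\times$ be the tautological character. Put $\varepsilon:=\eta^{\mathrm{sm}}\cdot r(\chi_R)$, where $\eta^{\mathrm{sm}}$ is the smooth part of $\eta$. On $\hat\mO_w$, this differs from the universal parameter $\eta\cdot r(\delta)$ by an algebraic homomorphism. So there is an integer $k$, independent of $w$, such that (H2) provides flags of parameter $\varepsilon$ and order $k$ at a Zariski dense set of points near each $x_w\in\mE$. By Proposition \ref{propFlags}, such flags exist over every Artinian quotient of $\hat\mO_w$.

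Now apply Proposition \ref{propFlags} to the Artinian quotients of $R$. It gives an ideal $I\subset R$ whose vanishing is equivalent to the existence of a flag. We have just shown that $I$ maps to zero in each $\hat\mO_w$. So $I=0$ by Lemma \ref{lemInject}. The derivative of $\chi_R$ is $y$, so $\varepsilon$ is smooth modulo $\fm_S$. We conclude by Lemma \ref{lemStrict}.

(2) By (H2) and density, the Sen operator over $\hat\mO_w$ has the same image in $\ft_H/W_H$ as $d\eta+r(w\nu-\rho_0+y)$. This element is conjugate to $\nu_H+r(w^{-1}y)$. It remains to note that $\ft_H/W_\fl\to\ft_H/W_H$ is \'etale at $\nu_H$.

(3) A root space of $\hat\bG$ centralizing $\nu$ would embed in $\fl$, so $\nu$ is regular. Here $\fl=\ft_H$, and $a$ maps to $w^{-1}y$ in $\hat\mO_w$. So the claim follows from (2) and Lemma \ref{lemInject}.
\end{proof}

From now on, equip $\fh$ with the trace form of a faithful representation of $H$. This form is nondegenerate and invariant, and is positive definite on rational cocharacters. The subspaces $\fn_H$ and $\fu$ are totally isotropic, and $\fu\perp\fl$. The pullback of the form to $\fa$ under $r$ is nondegenerate and $W$-invariant. We use it as the form $q$ of Section \ref{secTheta}.

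\begin{cor}\label{corNonzero}
For every nonzero $A$-module $M'$, we have $H(\Theta_\fl,M')\ne0$.
\end{cor}
\begin{proof}
By Proposition \ref{propTwoForms}(1), $q(\Theta_\fl)=q(\Theta)=0$ in $A$. By Lemma \ref{lemClifford}(1) and (4), $H(\Theta,M')\ne0$. Now apply Lemma \ref{lemClifford}(3) to $\Theta=\Theta_\fl+\Theta_\fu$.
\end{proof}

\subsection{Regular weights}\label{subsecReg}
\begin{thm}\label{thmRegular}
Assume {\rm(H1)} and {\rm(H2)}. Let $x=(\fp,\lambda_x\chi)\in\mE$ be such that $\rho_x$ is de Rham and $\varphi$-regular, with regular Hodge--Tate cocharacters. Then $\lambda:=\nu-\rho_0$ is dominant, and $\Hom_\fg(L(\lambda),\Pi^\la)^{N_0}$ contains a nonzero eigenvector with eigenvalues $(\fp,\chi)$. In particular, $\Pi[\fp]$ has nonzero locally algebraic vectors.
\end{thm}
\begin{proof}
By Proposition \ref{propTwoForms}(3), $\nu$ is regular, so $\lambda$ is dominant. The block $\mO_\lambda$ has finite global dimension, and its projectives have Verma filtrations. For $X\in\mO_\lambda$ with a finite projective resolution $X_\bullet$, put $\Phi^i(X):=H^i(J(X_\bullet))$. Then $\Phi^0(P)=J(P)$, and $\Phi^i(P)=0$ for $i\ne0$.

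Take $X=L(\lambda)$. By \eqref{eqAcyclic}, the complex $\Hom_\fg(X_\bullet,\Pi^\la)$ is a resolution of $\Hom_\fg(L(\lambda),\Pi^\la)$. The complex $J(X_\bullet)$ is a direct summand of it. So if the required eigenvector did not exist, all $\Phi^i(L(\lambda))$ would vanish. Proposition \ref{propCriterion} with $\tau=0$ would then give $H(a,M)=0$. Since $\Theta_\fl=r(a)$, this contradicts Corollary \ref{corNonzero}, by Lemma \ref{lemClifford}(2).
\end{proof}

\subsection{Irregular weights}\label{subsecIrr}
Now take $F=\QQ$, and let $\bG$ be part of a Shimura datum of dimension $d$. Assume that its derived group is simply connected, and that its center has the same split rank over $\QQ$ and $\mathbb R$. Choose $\rho_0$ algebraic. Let $\TT^S$ be the abstract spherical Hecke algebra over $\mO_E$, and let $\fm$ satisfy (V). Let $\Pi=\tilde H^d(K^p,E)_\fm$, and let $\TT$ be its completed Hecke algebra, assumed to be Noetherian. We assume (H2) with $H=\hat\bG$ and $r=\mathrm{id}$, together with the following.
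\begin{itemize}
\item[(H3)] There are an irreducible minuscule representation $V$ of $\hat\bG$ and a $\TT[G]$-module $\Pi'$ such that $\Pi[\fp^\infty]\cong(V\circ\rho)\otimes_\TT\Pi'$, equivariantly for $\TT$, $G$ and $\mathrm{Gal}_{\QQ_p}$.
\end{itemize}
We call $\nu$ \emph{non-degenerate} if some weight of $V$ has trivial stabilizer in $W_\nu$. The weights of $V$ are, up to sign, the conjugates of the Hodge cocharacter (see Lemma \ref{lemHorizontal}). So this says that some conjugate of $\nu$ is regular for all compact roots, which is the condition for a non-degenerate limit of discrete series.

\begin{thm}\label{thmIrregular}
In this setting, let $x=(\fp,\lambda_x\chi)\in\mE$ be such that $\rho_x$ is de Rham and $\varphi$-regular, and $\nu$ is non-degenerate. Then $\fp$ occurs in $H^*(X^{\mathrm{tor}}_{K^pK_p},\mathcal V)$ for some $K_p$ and some canonically extended automorphic vector bundle $\mathcal V$.
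\end{thm}

We first recall geometric Sen theory, due to Pan \cite{Pan22} for modular curves and to Rodr\'iguez Camargo \cite{RC22} in general. Let $P_\mu$ be the Hodge--Tate parabolic, with Levi quotient $M_\mu$, Weyl group $W_\mu$, and $Z_\mu:=Z(\operatorname{Lie}M_\mu)$. Let $\mO^\la$ be the sheaf of locally analytic functions on the toroidal compactification at infinite level over $\Cp$. A representation $U$ of $P_\mu$ gives a homogeneous bundle $\mathcal U$ on the flag variety. Put
\[Y(U):=R\Gamma(\mO^\la\otimes\pi_{\mathrm{HT}}^*\mathcal U).\]
This is a bounded complex of $\fg$-modules, on which $\TT^S$ acts in the derived category. It is exact in $U$, and $Y(U\otimes U')=Y(U)\otimes U'$ when $U'$ is a representation of $\bG$. We use the following facts \cite[Theorem 6.2.6, Proposition 6.2.8, Corollary 6.2.13, Theorem 7.2.1]{RC22}; see also \cite{LP26}.
\begin{itemize}
\item[(S1)] $Y(1)$ is the locally analytic completed cohomology complex, tensored with $\Cp$.
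\item[(S2)] The nilradical of the universal parabolic subalgebra kills $\mO^\la$. The resulting \emph{horizontal} action of $Z_\mu$ on $\mO^\la$ extends that of $Z(\fg)$. It commutes with $G$, with $\TT^S$, and with functions on the flag variety. Identify $\operatorname{Spec}Z_\mu$ with $\ft^*/W_\mu$ over $\ft^*/W$. Then the Sen operator acts as $\langle\mu,\cdot\rangle$ plus a constant, for a suitable sign of the Hodge cocharacter $\mu$.
\item[(S3)] $R\Gamma(\fg,Y(U))=\varinjlim_{K_p}R\Gamma_{\mathrm{prok\acute et}}(X^{\mathrm{tor}}_{K^pK_p},\hat\mO\otimes\pi_{\mathrm{HT}}^*\mathcal U)$.
\end{itemize}
For a representation $U$ of $M_\mu$, the sheaf in (S3) is an automorphic vector bundle tensored with $\hat\mO$, up to Tate twists. The higher direct images of $\hat\mO$ are bundles of logarithmic differentials. So $H^*(\fg,Y(U))$ has a finite filtration by subquotients of classical coherent cohomology, for any $U$.

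Let $Z_\mu$ act on every $Y(U)$ through the factor $\mO^\la$. A subscript $\nu$ will denote the generalized eigenspace for the image of $\nu$ in $\ft^*/W_\mu$. The cocharacter $\mu$ of $T$ may be chosen freely in its $W$-orbit. If $W_\mu\cap W_\nu=1$, the completion of $Z_\mu$ at $\nu$ is the ring of formal functions of a variable $\nu+a\in\ft^*$.

\begin{lem}\label{lemHorizontal}
We can choose $\mu$ with $W_\mu\cap W_\nu=1$. For this choice, $q(a)$ kills $M_\nu$, and $H(a,M_\nu)\ne0$.
\end{lem}
\begin{proof}
By (H3) and \eqref{eqHodge}, we have $\bigcup_kJ(P_k)_{\Cp}=V\otimes M'_\infty$ for an $R_{\Cp}$-module $M'_\infty$, and the Sen operator acts on it by $\nu_H+\Theta_\fl$. Likewise $M=V\otimes M'$ for a nonzero $A$-module $M'$. The dual $\bM_{\Cp}$ of $V\otimes M'_\infty$ is free over $S_{\Cp}$, and $R_{\Cp}$ is reduced. So identities between $R_{\Cp}$-linear operators can be checked on this dual, at the geometric generic points of $R_{\Cp}$.

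At such a point, $Z(\fg)$ acts through $\nu+b$, where $b=w^{-1}y$ has algebraically independent coordinates. By Proposition \ref{propTwoForms}(2), we can conjugate in the Levi subgroup of $\fl$ so that $\Theta_\fl=b$. The algebra $Z_\mu$ acts semisimply, through points $u(\nu+b)$ with $u\in W_\mu\backslash W$. Compare the two expressions for the Sen operator on the part where $V$ has weight $\mu_1$. We find that $\langle\mu,ub\rangle-\langle\mu_1,b\rangle$ is constant, so
\begin{equation}\label{eqWeights}
\mu_1=u^{-1}\mu .
\end{equation}
Thus the weights of $V$ are the conjugates of $\mu$. By non-degeneracy, we can choose $\mu$ with $W_\mu\cap W_\nu=1$.

Now $\mu$ pairs to $\pm1$ with every coroot of $\fl$. Hence no sum of two coroots of $\fl$ is a coroot, and $\fl=\mathfrak z\oplus\mathfrak{sl}_2^{\oplus m}$ with $\mathfrak z$ central. Let $\alpha_1,\dots,\alpha_m\in\ft^*$ be the coroots of $\fl$ with $\langle\mu,\alpha_i\rangle=1$. They are mutually orthogonal, and orthogonal to $\mathfrak z$. Write $\Theta_\fl=\Theta_{\mathfrak z}+\sum_i\Theta_i$. The weight spaces for $W_\nu\mu$ span an $\fl$-subrepresentation $V'\subset V$, which is the tensor product of the standard representations of the $m$ copies of $\mathfrak{sl}_2$.

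By \eqref{eqWeights}, the idempotent of $\nu$ is the projector onto $V'$. On the line of weight $u^{-1}\mu$ with $u\in W_\nu$, the vector $a$ acts as $ub$. The coefficient of $\alpha_i$ in $ub$ is the eigenvalue of $\Theta_i$ on that line. Therefore
\[M_\nu=V'\otimes M',\qquad a=\Theta_{\mathfrak z}+\sum_i\alpha_i\otimes\Theta_i\quad\text{on }V'\otimes M'.\]

On $\Cl(\ft^*)\otimes V'$, let $\mathfrak z$ act by Clifford multiplication, and let an element $X$ of the $i$-th $\mathfrak{sl}_2$ act by $\alpha_i\otimes X$. The different summands of $\fl$ anticommute, and $(\alpha_i\otimes X)^2=-q(\alpha_i)\det X=q(X)$. So this is a graded $\Cl(\fl)$-module. On its tensor product with $M'$, the element $\Theta_\fl$ acts as Clifford multiplication by $a$. We conclude by Corollary \ref{corNonzero} and Lemma \ref{lemClifford}(2).
\end{proof}

For a character $\xi$ of $M_\mu$, let $P^\xi$ be defined like $P_1$, with $\nu$ replaced by the dominant conjugate of $\nu+\xi$. Thus $P^0=P_1$.

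\begin{lem}\label{lemTwist}
The $Z_\mu\otimes\TT^S$-module $\Ext^i_\fg(P^\xi,Y(\xi))_\nu$ is independent of $\xi$.
\end{lem}
\begin{proof}
Put $D^i(U):=\Ext^i_\fg(\Delta(-\rho_0),Y(U))$. Let $U'$ be the irreducible representation of $\bG$ with extremal weight $-\nu-\xi$. By adjunction, the module in question is $D^i(\xi\otimes U')_\nu$.

Let $U$ be a representation of $M_\mu$. Then $Y(U)$ has a second, diagonal, horizontal action of $Z_\mu$, which extends the action of $Z(\fg)$ on $Y(U)$. Its only eigenvalue on $D^i(U)$ is $0$, because $\Delta(-\rho_0)$ has infinitesimal character $0$. By Kostant's identity for the two actions of the center on a tensor product \cite{Kos75}, the first action is then locally finite, and its eigenvalues are negatives of weights of $U$. So $D^i(U)_\nu=0$ unless $-\nu$ is a weight of $U$.

Filter $\xi\otimes U'$ by irreducible representations of $M_\mu$. Exactly one of them has the weight $-\nu$, namely the one with extremal weight $-\nu$. This representation does not depend on $\xi$.
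\end{proof}

\begin{proof}[Proof of Theorem \ref{thmIrregular}]
Suppose that $\fp$ does not occur in coherent cohomology. Choose $\mu$ as in Lemma \ref{lemHorizontal}. Let $\xi$ be a large multiple of the determinant of the nilradical of $\operatorname{Lie}P_\mu$, so that $\nu+\xi$ is regular. On the corresponding regular block of category $\mO$, consider
\[\Phi^i(X):=\big(\Ext^i_\fg(X,Y(\xi))_\nu\big)_\fp,\]
where the last subscript is localization over $\TT^S\otimes\Cp$. By (S3), every $\Phi^i$ kills the finite-dimensional simple object. The big projective of this block is $P^\xi$. The vector $a$ of Section \ref{secTheta} acts on $\Phi^i(P^\xi)$ as the horizontal vector $a$, up to an element of $W$.

Completed cohomology is the direct sum of its localizations at finitely many maximal ideals. By prime avoidance, there is $\tau\in\TT^S$ which vanishes at $\fp$ and is invertible on every summand other than that of $\fm$. By (V), (S1) and \eqref{eqAcyclic}, $\tau$ is bijective on $\Ext^i_\fg(P_1,Y(1))$ for $i\ne d$. It is also bijective on the kernel of the $Z_\mu$-linear surjection
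\[\Ext^d_\fg(P_1,Y(1))\to\Hom_\fg(P_1,\Pi^\la_{\Cp}).\]
By Lemma \ref{lemTwist}, Proposition \ref{propCriterion} applies, and $\tau$ is bijective on $H(a,\Phi^d(P^\xi))$. The long exact sequence of homology then shows that $\tau$ is bijective on
\[H\big(a,(\Hom_\fg(P_1,\Pi^\la_{\Cp})_\nu)_\fp\big).\]
By Subsection \ref{subsecGlue}, this group has $H(a,M_\nu)$ as a direct summand, and $\tau$ is nilpotent on that summand. So $H(a,M_\nu)=0$, contrary to Lemma \ref{lemHorizontal}.
\end{proof}

\section{Arithmetic corollaries}\label{secArith}
We now verify the hypotheses in the cases of Theorem \ref{thmIntroEx}. The first step is the usual density argument, as in \cite{Che05,BHS17}.

\begin{prop}\label{propH2}
Let $\Pi$ be completed cohomology as in the introduction, satisfying {\rm(H1)}. Let $r$, $\eta$ and $\rho$ be as in the first sentence of {\rm(H2)}, with $r$ sending regular dominant weights to regular dominant cocharacters. Consider the classical cuspidal points $z$ near $\fp$, of sufficiently regular weight, whose components above $p$ are irreducible principal series. Put $\varepsilon_z:=\eta\cdot r(\delta_z)$. Suppose that at these points $\rho_z$ is de Rham, with Sen operator conjugate to $d\varepsilon_z$, and with Weil--Deligne representation given by the smooth part of $\varepsilon_z$. Then {\rm(H2)} holds.
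\end{prop}
\begin{proof}
Let $x'\in\mE$ lie above $\fp$ and have locally algebraic character. By (J2), it has an affinoid neighborhood $\mathcal N$ such that $\mM(\mathcal N)$ is finite projective over a polydisc $\mathcal W$ in weight space. We may assume that the slopes are constant on $\mathcal N$. The locally algebraic weights whose algebraic part $\lambda$ is dominant and far from the walls are Zariski dense in $\mathcal W$. The points above them are then Zariski dense in $\mathcal N$.

At such a weight, the whole fiber of $\mM(\mathcal N)$ is classical. Otherwise a theta operator would produce an eigenvector of weight $s\cdot\lambda$ with a non-integral eigenvalue for $T^+$, which is impossible as $\Pi$ is unitary (cf.\ \cite[Theorem 4.4.5]{Eme06a}). The fiber is cuspidal, by (V) and the regularity of $\lambda$ in the Shimura case. So $\TT$ acts on it semisimply.

The smooth characters which occur have very negative valuation at $\alpha^\vee(p)$ for each positive root $\alpha$. They are therefore regular, and their principal series are irreducible. So $T$ acts semisimply too. A nilpotent function on $\mathcal N$ thus kills a dense set of fibers of a projective module, and must be zero.

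Finally, let $z$ be one of these points. Its Weil--Deligne representation gives a flag in $D_\rig[1/t]$ of parameter $\varepsilon_z$. Since $d\varepsilon_z$ is dominant, $\langle\omega_i,d\varepsilon_z\rangle$ is the largest Sen weight of $U_i\circ\rho_z$ at each embedding. So this flag has order $0$, and $(\rho_z,\varepsilon_z)$ is refined.
\end{proof}

The two corollaries use the endoscopic classification \cite{Art13,Tai19,GT19}, and so share its dependence on the twisted weighted fundamental lemma. Theorems \ref{thmRegular} and \ref{thmIrregular} do not use it.

\begin{cor}\label{corClassical}
Theorem \ref{thmIntroEx}{\rm(1)} holds.
\end{cor}
\begin{proof}
Let $r:\hat\bG\to H=\GL_n$ be the standard representation. Thus $n=2g+1$ for the symplectic groups, and $n=2g$ for $\mathrm{SO}_{2g+1}$. By \cite{Art13,Tai19}, the classical forms in $\Pi$ transfer to $\GL_n$; for $\GSp_{2g}$ we first restrict to $\mathrm{Sp}_{2g}$. They therefore have $n$-dimensional Galois representations. Classical forms are dense in $\Pi$ by (H1). So the universal deformation ring of the residual pseudocharacter acts on $\Pi$. It is Noetherian \cite{Che14}, and we take it as $\TT$.

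Since $\rho_x$ is absolutely irreducible, the universal pseudocharacter comes from a representation $\rho$ on an affinoid neighborhood of $\fp$, and $\rho$ is irreducible at every point of this neighborhood \cite{Che14}. At a classical point there, the transfer to $\GL_n$ is consequently cuspidal, and it is regular algebraic and self-dual. An irreducible principal series transfers to the principal series given by $r$. Local--global compatibility at $p$ \cite{Car14} now gives the hypothesis of Proposition \ref{propH2}, with $\eta$ the product of the usual cyclotomic and modulus twists. Theorem \ref{thmRegular} applies.
\end{proof}

\begin{cor}\label{corGSp4}
Theorem \ref{thmIntroEx}{\rm(2)} holds.
\end{cor}
\begin{proof}
Since $\bar\rho_\fm$ is absolutely irreducible, every cuspidal $\pi$ of regular weight contributing to $\Pi$ is of general type. By \cite{Wei05,GT19}, it contributes $\pi_f\otimes\rho_\pi$ to $H^3$, where $\rho_\pi$ is a four-dimensional symplectic representation attached to the transfer of $\pi$ to $\GL_4$. These representations interpolate to $\rho:\mathrm{Gal}_\QQ\to\GSp_4(\TT)$. The ring $\TT$ is a quotient of a deformation ring, so it is Noetherian.

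The kernel of the surjection $\TT[\mathrm{Gal}_\QQ]\to M_4(\TT)$ kills the classical forms, and hence kills $\Pi$ by density. This gives (H3), by Morita equivalence. We identify $\GSp_4$ with $\hat\bG$ so that $\rho_\pi$ corresponds to $\pi$. Hypothesis (H2) follows from \cite{Car14} and Proposition \ref{propH2}, since $\GL_4\times\GL_1$ detects conjugacy of semisimple representations into $\GSp_4$.

The Hodge--Tate weights are not all equal, so $W_\nu$ is trivial or generated by one reflection. Every reflection moves some weight of the four-dimensional representation. So $\nu$ is non-degenerate, and Theorem \ref{thmIrregular} applies.
\end{proof}

\begin{thebibliography}{BCGP25}
\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[BCGP25]{BCGP25} G. Boxer, F. Calegari, T. Gee, V. Pilloni, \emph{Modularity theorems for abelian surfaces}, arXiv:2502.20645.
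\bibitem[Ber08]{Ber08} L. Berger, \emph{\'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es}, Ast\'erisque 319 (2008).
\bibitem[BHS17]{BHS17} C. Breuil, E. Hellmann, B. Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).
\bibitem[BHS19]{BHS19} C. Breuil, E. Hellmann, B. Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).
\bibitem[Car14]{Car14} A. Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
\bibitem[Che05]{Che05} G. Chenevier, \emph{Une correspondance de Jacquet--Langlands $p$-adique}, Duke Math. J. 126 (2005).
\bibitem[Che14]{Che14} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, LMS Lecture Note Ser. 414, 2014.
\bibitem[CS17]{CS17} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
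\bibitem[Eme06a]{Eme06a} M. Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'ENS 39 (2006).
\bibitem[Eme06b]{Eme06b} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).
\bibitem[Fon04]{Fon04} J.-M. Fontaine, \emph{Arithm\'etique des repr\'esentations galoisiennes $p$-adiques}, Ast\'erisque 295 (2004).
\bibitem[GT19]{GT19} T. Gee, O. Ta\"ibi, \emph{Arthur's multiplicity formula for $\GSp_4$ and restriction to $\mathrm{Sp}_4$}, J. \'Ec. polytech. Math. 6 (2019).
\bibitem[HHS24]{HHS24} E. Hellmann, V. Hernandez, B. Schraen, \emph{Patching and multiplicities of $p$-adic eigenforms}, preprint, 2024.
\bibitem[HL23]{HL23} L. Hamann, S. Y. Lee, \emph{Torsion vanishing for some Shimura varieties}, preprint, 2023.
\bibitem[Hum08]{Hum08} J. Humphreys, \emph{Representations of semisimple Lie algebras in the BGG category $\mO$}, Grad. Stud. Math. 94, 2008.
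\bibitem[Jia23]{Jia23} Y. Jiang, \emph{Theta operator equals Fontaine operator on modular curves}, preprint, 2023.
\bibitem[Jia26a]{Jia26a} Y. Jiang, \emph{Classicality for Hilbert modular forms}, arXiv:2605.18426.
\bibitem[Jia26b]{Jia26b} Y. Jiang, \emph{Fontaine operators and Vinberg semigroups}, arXiv:2611.35340.
\bibitem[Kis03]{Kis03} M. Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. 153 (2003).
\bibitem[Kos75]{Kos75} B. Kostant, \emph{On the tensor product of a finite and an infinite dimensional representation}, J. Funct. Anal. 20 (1975).
\bibitem[KPX14]{KPX14} K. Kedlaya, J. Pottharst, L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem[KR08]{KR08} M. Khovanov, L. Rozansky, \emph{Matrix factorizations and link homology}, Fund. Math. 199 (2008).
\bibitem[LP26]{LP26} K.-W. Lan, L. Pan, \emph{Some vanishing results for the rational completed cohomology of Shimura varieties}, arXiv:2603.27932.
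\bibitem[Pan22]{Pan22} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).
\bibitem[Pan22b]{Pan22b} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves II}, arXiv:2209.06366.
\bibitem[RC22]{RC22} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.
\bibitem[Saa72]{Saa72} N. Saavedra Rivano, \emph{Cat\'egories tannakiennes}, Lecture Notes in Math. 265, 1972.
\bibitem[Soe90]{Soe90} W. Soergel, \emph{Kategorie $\mO$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. 3 (1990).
\bibitem[ST05]{ST05} P. Schneider, J. Teitelbaum, \emph{Duality for admissible locally analytic representations}, Represent. Theory 9 (2005).
\bibitem[Ta\"i19]{Tai19} O. Ta\"ibi, \emph{Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups}, J. Eur. Math. Soc. 21 (2019).
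\bibitem[Wei05]{Wei05} R. Weissauer, \emph{Four dimensional Galois representations}, Ast\'erisque 302 (2005).
\bibitem[YZ25]{YZ25} X. Yang, X. Zhu, \emph{On the generic part of the cohomology of Shimura varieties of abelian type}, preprint, 2025.
\end{thebibliography}
\end{document}
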